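# Sharp Wasserstein rates without a lower bound on the density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants, the minimax rate for estimating an $s$-Hölder density on the unit cube in the Wasserstein distance $W_p$. The result holds for every dimension $d$, every $s>0$ and every $1<p<\infty$, and the density may vanish. Matching bounds were previously known for $s<1$ and $p\ge2$, with a logarithmic gap in the critical case. We also show that the logarithm in the Fournier–Guillin bound for the empirical measure in dimension $d=2p$ is unnecessary when $p>1$.

## 1. Results

Throughout, $X_1,\dots,X_n$ are i.i.d., $\mu_n$ is their empirical measure, and $\Omega=[0,1)^d$. We identify densities with measures.

### Smooth densities

Let $\mathcal F(s,L)$ be the set of probability densities $f\le L$ on $\Omega$ with the following property: for each dyadic cube $Q$, of side $h_Q$, there is a polynomial $P^f_Q$ of degree at most $\lfloor s\rfloor$ such that
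$$|f-P_Q^f|\le Lh_Q^s\quad\text{on }Q.$$
By Taylor's theorem, the densities in any Hölder ball of order $s$ belong to such a class.

To our knowledge, the best previous results are those of Niles-Weed and Berthet [NWB].

* For densities bounded away from zero and $d\ge3$, they found the minimax rate $n^{-(1+s)/(d+2s)}$.
* For densities that may vanish, they proved the lower bound $n^{-(1+s/p)/(d+s)}\vee n^{-1/(2p)}$.
* They matched this lower bound for $s<1$ and $p\ge2$, losing a factor $\log n$ when $d-s=2p$.

We settle the problem for all $s>0$ and $p>1$. Put
$$\rho_n=\max\Big\{n^{-\frac1{2p}},\ n^{-\frac{1+s/p}{d+s}},\ n^{-\frac{1+s}{d+2s}}\Big\}.$$

**Theorem 1.** *Let $d\ge1$, $s>0$, $1<p<\infty$ and $L\ge1$. There is an estimator $\hat f$ such that*
$$\sup_{f\in\mathcal F(s,L)}\mathbb E_f\,W_p^p(\hat f,f)\le C\rho_n^p .$$
*If $L\ge L_0(d,s)$, every estimator $\tilde\mu$ satisfies $\sup_f\mathbb E_fW_p(\tilde\mu,f)\ge c\rho_n$, already over a Hölder ball contained in $\mathcal F(s,L)$. The constants $c,C>0$ depend only on $d,s,p,L$.*

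The upper bound is the new part. It covers all $s\ge1$ and the range $1<p<2$, and it has no logarithm in any critical case. For example, when $d=10$, $p=2$ and $s=6$, the upper bound of [NWB] gives $n^{-3/22+\varepsilon}$, whereas the true rate is $n^{-1/4}$. The third term in $\rho_n$ is redundant for $p\ge2$, but it dominates when $d\ge3$ and $p$ is close to $1$. Our estimator depends on $s,L,p$, and we make no claim of computational efficiency.

### The critical dimension

For measures with enough moments, Fournier and Guillin [FG], building on [DSS], bounded $\mathbb EW_p^p(\mu_n,\mu)$ by a multiple of $n^{-1/2}$, $n^{-1/2}\log(1+n)$ or $n^{-p/d}$, according as $d<2p$, $d=2p$ or $d>2p$. The first and third bounds are sharp.

They asked whether the logarithm can be reduced to its square root. That is the correct order for $p=1$, $d=2$ [AKT, BL]. For $p>1$ the logarithm persists in [F], and its necessity is recorded as open in [HSM]. We remove it entirely.

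**Theorem 2.** *Let $d\ge3$, $p=d/2$ and $\kappa>2p$. For every probability measure $\mu$ on $\mathbb R^d$,*
$$\mathbb E\,W_p^p(\mu_n,\mu)\le C_{d,\kappa}\Big(\int|x|^\kappa d\mu\Big)^{p/\kappa}n^{-1/2}.$$

A two-point measure shows that this rate is optimal. The theorem includes $W_2$ in $\mathbb R^4$.

### Method

The starting point is the idea of Giné and Nickl [GN] that the building blocks of a multiresolution analysis form a Vapnik–Červonenkis (VC) class, with constants independent of the resolution. Talagrand's inequality then controls them at the scale of their variance, and the error against a test function can be summed level by level.

When the density may vanish, mass cannot cheaply cross its zero set, and a fixed wavelet basis does not see this. We therefore apply the idea to Haar-type systems adapted to the unknown density. Their cells satisfy a uniform Poincaré inequality. Moreover, the cells for *all* densities and *all* resolutions lie in a single VC class. Both facts come from the next theorem.

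"Definable" means definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [DM]. Every definable family of sets is a VC class [La]. We write $u_A$ or $\langle u\rangle_A$ for the Lebesgue average of $u$ over $A$.

**Theorem 3.** *Let $(S_t)_{t\in\mathbb R^N}$ be a semialgebraic family of subsets of $[0,1]^d$. There are finitely many definable families $(A^1_t),\dots,(A^K_t)$ of open sets with the following properties. For each $t$, the sets $A^i_t$ are disjoint subsets of $S_t$ and cover it up to a null set. For $1\le q<\infty$, every nonempty $A=A_t^i$ and every locally Lipschitz $u:\mathbb R^d\to\mathbb R$,*
$$\int_A|u-u_A|^q\le C\int_A|\nabla u|^q,$$
*where $C$ does not depend on $t$ or $u$.*

Dumbbells with thin necks show that cutting is necessary even for connected $S_t$. For functions vanishing on the boundary, a uniform inequality appears in [VV].

**Notation.** Implicit constants depend only on the fixed parameters. Let $q=p/(p-1)$ and $h_j=2^{-j}$. Let $\mathcal D_j$ be the set of half-open dyadic cubes of side $h_j$ in $\Omega$. The function $u_j$ equals $u_Q$ on each $Q\in\mathcal D_j$.

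## 2. Two transport lemmas

Let $\mu\ne\nu$ be probability measures on $\Omega$. Put $W=W_p(\mu,\nu)$, $w=\mu+\nu$ and $\xi=\nu-\mu$.

**Lemma 4.** *There are a $1$-Lipschitz function $r:\mathbb R^d\to(0,\infty)$ and a locally Lipschitz function $u$ such that*
$$|\nabla u|\le r^{p-1}\ \text{a.e.},\qquad \mathcal E:=\int r^p\,dw\lesssim W^p,\qquad W^p\lesssim\int u\,d\xi .$$

*Proof.* Let $\Gamma$ be the support of an optimal plan. Kantorovich duality gives continuous $\varphi,\psi$ on $\bar\Omega$ with $\psi(y)-\varphi(x)\le|x-y|^p$, and with equality on $\Gamma$. Set
$$r(z)=W+\min_{(x,y)\in\Gamma}\max\{|z-x|,|z-y|\}.$$
This function is $1$-Lipschitz, and $r(x),r(y)\le W+|x-y|$ on $\Gamma$. Hence $\mathcal E\lesssim W^p$.

Let $D(x,y)$ be the infimum of $\int_c r^{p-1}$ over rectifiable curves $c$ from $x$ to $y$. We claim that
$$\psi(y)-\varphi(x)\le C_0D(x,y)\qquad(x,y\in\bar\Omega),\tag{1}$$
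where $C_0=2\cdot6^p$. Given $c$, mark points $z_0=x,z_1,\dots,z_I$ on it and write $r_i=r(z_i)$. Choose the points so that the arc from $z_i$ to $z_{i+1}$ has length $r_i/2$ and the arc after $z_I$ is shorter than $r_I/2$.

If $I=0$, then $r\ge|x-y|$ on $c$, so $|x-y|^p\le\int_cr^{p-1}$.

Suppose $I\ge1$. Since $r\ge r_i/2$ on the $i$th arc, we have $\sum_{i<I}r_i^p\le2^p\int_cr^{p-1}$. Choose $(x_i,y_i)\in\Gamma$ with both points within $r_i$ of $z_i$. As $\psi(y_i)\ge\varphi(x_i)$,
$$\psi(y)-\varphi(x)\le[\psi(y_0)-\varphi(x)]+\sum_{i=1}^{I-1}[\psi(y_i)-\varphi(x_{i-1})]+[\psi(y)-\varphi(x_{I-1})].$$
Since $r_{i+1}\le3r_i/2$, the brackets are at most $r_0^p$, $(3r_{i-1})^p$ and $(3r_{I-1})^p$, respectively. This proves (1).

Now let $u(z)=\inf_{x\in\bar\Omega}\{\varphi(x)/C_0+D(x,z)\}$. Then $|\nabla u|\le r^{p-1}$, and $\psi\le C_0u\le\varphi$ on $\bar\Omega$. Therefore $C_0\int u\,d\xi\ge\int\psi\,d\nu-\int\varphi\,d\mu=W^p$. ∎

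Write $\Psi(T)=T+\mathcal E^{1/q}T^{1/p}$. Lemma 4 and Young's inequality give the implication
$$\int u\,d\xi\lesssim\Psi(T)\quad\Longrightarrow\quad W^p\lesssim T.\tag{2}$$
Let $Q$ be a dyadic cube, $x\in Q$, and $Q'$ a child of $Q$. The Lipschitz property of $r$ and the $L^1$ Poincaré inequality on a cube give
$$\operatorname{osc}_Qu\lesssim h_Qr(x)^{p-1}+h_Q^p,\qquad|u_{Q'}-u_Q|\lesssim h_Q\langle r^{p-1}\rangle_Q.\tag{3}$$

The next lemma replaces the usual sum over scales by a supremum. This is where $p>1$ is essential. Let $\gamma=(p-1)/2$ and $\omega(t)=t^\gamma+t^{p-1}$.

**Lemma 5.** *Let $0\le b_Q\le w(Q)$, with only finitely many $b_Q$ nonzero. Then*
$$\sum_Qb_Qh_Q^p\,\langle\omega(r/h_Q)\rangle_Q\lesssim\Psi(T_b),\qquad T_b:=\int_\Omega\sup_{Q\ni x}h_Q^{p-d}b_Q\,dx.$$

*Proof.* Call $Q$ small if $\inf_Qr\ge h_Q$. On a cube that is not small, $r\le(1+\sqrt d)h_Q$. Thus the sum of $\omega(r(x)/h_Q)$ over such cubes containing $x$ is bounded. These cubes contribute $O(T_b)$.

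Let $R$ be a maximal small cube. Let $r_R=\inf_Rr$, and let $T_R$ be the part of the integral $T_b$ over $R$. Since $r\asymp r_R$ on $R$, a cube $Q\subset R$ contributes $O(b_Qh_Qr_R^{p-1})$. At each level,
$$\sum_{Q\in\mathcal D_j,\,Q\subset R}b_Q\le\min\{w(R),h_j^{-p}T_R\}.$$
So the cubes in $R$ contribute at most a constant times
$$r_R^{p-1}\sum_jh_j\min\{w(R),h_j^{-p}T_R\}\lesssim\big(r_R^pw(R)\big)^{1/q}T_R^{1/p}.$$
The cubes $R$ are disjoint, and Hölder's inequality completes the proof. ∎

## 3. Proof of Theorem 2

First suppose that $\mu(\Omega)=1$. Apply Section 2 with $\nu=\mu_n$. Let $J$ be the largest integer with $nh_J^d\ge1$, so that $h_J^p\asymp n^{-1/2}$. For a cube $Q$ of level less than $J$, put $b_Q=\sum_{Q'}|\xi(Q')|$, where the sum is over its children. Telescoping and (3) give
$$\int u\,d\xi\lesssim\Psi(h_J^p)+\sum_Qb_Qh_Q\langle r^{p-1}\rangle_Q.\tag{4}$$

**Light cubes.** If $\mu(Q)<1/n$, then $\mathbb Eb_Q\le2/n$. By Lemma 5, these cubes contribute $O(\Psi(T_0))$, where $T_0=\sum_{Q\text{ light}}h_Q^pb_Q$. Moreover,
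$$\mathbb ET_0\lesssim n^{-1}\sum_{j<J}h_j^{p-d}\lesssim n^{-1/2}.$$

**Heavy cubes.** For the remaining cubes write $b_Q=Z_Q\sqrt{\mu(Q)/n}$. Bernstein's inequality gives $\mathbb P(Z_Q>t)\lesssim e^{-ct}$.

Let $D_Q=\mu(Q)/|Q|$. Let $i(Q)$ be the least $i\ge1$ such that some descendant $R$, $i$ generations below $Q$, has $D_R<D_Q/2$. Put $i(Q)=\infty$ if there is none.

Fix $0\le i<i(Q)$. Each descendant $R$ at depth $i$ satisfies $|R|/|Q|\le2\mu(R)/\mu(Q)$. For $x\in R$,
$$r(x)\le\inf_Rr+\min\{r(x),\sqrt d\,2^{-i}h_Q\}\le\inf_Rr+C\big(2^{-i}h_Qr(x)\big)^{1/2}.$$
Take $i=i(Q)-1$, or let $i\to\infty$ if $i(Q)=\infty$. We obtain
$$\langle r^{p-1}\rangle_Q\lesssim\frac1{\mu(Q)}\int_Qr^{p-1}d\mu+2^{-\gamma i(Q)}h_Q^{p-1}\langle(r/h_Q)^\gamma\rangle_Q.\tag{5}$$

By Hölder's inequality, the first term in (5) contributes $O(\Psi(T_1))$ to (4), where
$$T_1=\Big(\sum_{j<J}S_j^{1/p}\Big)^p,\qquad S_j=h_j^p\sum_{Q\in\mathcal D_j\text{ heavy}}\mu(Q)\Big(\frac{b_Q}{\mu(Q)}\Big)^p.$$
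Since $p\ge3/2$ and $n\mu(Q)\ge1$,
$$\mathbb ES_j\lesssim h_j^pn^{-3/4}\sum_{Q\in\mathcal D_j}\mu(Q)^{1/4}\le n^{-1/2}(nh_j^d)^{-1/4}.$$
Minkowski's inequality gives $\mathbb ET_1\lesssim n^{-1/2}$.

By Lemma 5, the second term in (5) contributes $O(\Psi(T_2))$, where
$$T_2=n^{-1/2}\int_\Omega\sup_{Q\ni x,\ Q\text{ heavy}}2^{-\gamma i(Q)}Z_Q\sqrt{D_Q}\,dx.$$
To bound $T_2$, let $D_j$ be the function equal to $D_Q$ on each $Q\in\mathcal D_j$. For $Q\in\mathcal D_j$ with $D_Q>0$,
$$\int_Q\big(\sqrt{D_j}-\sqrt{D_{j+i}}\big)=\int_Q\frac{(\sqrt{D_j}-\sqrt{D_{j+i}})^2}{2\sqrt{D_Q}}\ge0.$$
If $i(Q)=i$, this integral is at least $c2^{-id}|Q|\sqrt{D_Q}$. Its sum over all $Q$ and $j$ telescopes to at most $i$. Hence
$$\sum_{i(Q)=i}|Q|\sqrt{D_Q}\lesssim i2^{id}.\tag{6}$$
Doob's inequality gives $|\{\sup_jD_j>t\}|\le1/t$, so $\int\sup_j\sqrt{D_j}\le2$. Therefore, for any $C_2>0$,
$$\sqrt n\,T_2\le\sum_{i\ge1}2^{-\gamma i}\Big(2C_2i+\sum_{Q\text{ heavy},\ i(Q)=i}|Q|\sqrt{D_Q}\,(Z_Q-C_2i)_+\Big).$$
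Choose $C_2$ so that $\mathbb E(Z_Q-C_2i)_+\lesssim2^{-id}$. Then (6) gives $\mathbb ET_2\lesssim n^{-1/2}$.

By (2), $W^p\lesssim h_J^p+T_0+T_1+T_2$. This proves the bound $Cn^{-1/2}$ on $\Omega$, and by scaling on any fixed cube.

**Unbounded support.** Normalize so that $\int|x|^\kappa d\mu=1$. Let $B_0=(-1,1]^d$ and $B_l=2^lB_0\setminus2^{l-1}B_0$. Let $R_l\mu$ be $\mu$ conditioned on $B_l$ and scaled by $2^{-l}$. The shell decomposition in [FG, proof of Lemma 5] gives
$$W_p^p(\mu_n,\mu)\lesssim\sum_l2^{pl}\Big(|\xi(B_l)|+\mu_n(B_l)W_p^p(R_l\mu_n,R_l\mu)\Big).$$
Given the count $N_l=n\mu_n(B_l)$, the measure $R_l\mu_n$ is the empirical measure of $N_l$ samples from $R_l\mu$. So the $l$th bracket has expectation at most $C\sqrt{\mu(B_l)/n}\lesssim2^{-\kappa l/2}n^{-1/2}$. The series converges because $\kappa>2p$. ∎

## 4. Proof of Theorem 3

We use two published results. "Subanalytic" means globally subanalytic, which includes semialgebraic.

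**Preparation theorem** (Parusiński; Lion and Rolin [LR]; see [CM, Theorem 2.4]). Let $\mathcal G$ be a finite set of subanalytic functions on a subanalytic set $X\subset\mathbb R^m\times\mathbb R$ with bounded vertical fibres. Then $X$ has a finite partition into subanalytic graphs and cylinders $\{(x,z):x\in B,\ a(x)<z<b(x)\}$ with the following property. For each cylinder there is a subanalytic function $\theta$ on $B$, whose graph misses the cylinder, such that every $G\in\mathcal G$ has the form
$$G=c_0(x)\zeta^{e_0}\,U\big(c_1(x)\zeta^{e_1},\dots,c_l(x)\zeta^{e_l}\big),\qquad\zeta=|z-\theta(x)|.\tag{7}$$
Here the $c_i$ are subanalytic, the $e_i$ are rational, and the argument of $U$ is bounded. The function $U$ is analytic and of constant nonzero sign near the closure of the range of its argument.

**Cross-ratio isoperimetry** (Lovász and Vempala [LV]). Let $\pi$ have a log-concave density supported on a convex body. If $a,y,y',b$ lie in this order on a chord with endpoints $a,b$, put
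$$\mathsf d(y,y')=\frac{|y-y'|\,|a-b|}{|a-y|\,|y'-b|}.$$
Every measurable partition $S_1,S_2,S_3$ of the body satisfies $\pi(S_3)\ge\mathsf d(S_1,S_2)\pi(S_1)\pi(S_2)$.

### Tame functions

Consider a family of open convex sets $\Pi_t\subset\mathbb R^d$, possibly empty. All bounds below are uniform in $t$, which we suppress. For $y\in\Pi$ put
$$\|v\|_y=1/\sup\{\lambda>0:y\pm\lambda v\in\Pi\}.$$
Call a $C^1$ function $b$ on $\Pi$ *tame* if $|b|\lesssim1$ and $|Db(y)v|\lesssim\|v\|_y$. Call a function *monomial* if it is identically zero or equals $\pm e^{\ell+b}$, where $b$ is tame and $\ell$ is affine with coefficients definable in $t$.

Tameness is preserved by restriction to a smaller open convex set and by adding a dummy variable. A function that is $C^1$ near the closure of the range of a tame tuple gives a tame function when composed with that tuple. Products of monomials, and powers of positive monomials, are monomial.

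Also, *bounded monomials are tame*. Indeed, if $\ell\le C$ on $\Pi$, then $|D\ell\,v|\le(C-\ell(y))\|v\|_y$, and $(C-\ell)e^\ell$ is bounded.

A *chart* is a definable family of open convex sets $\Pi_t$ together with a definable family of injective $C^1$ maps $\Phi_t:\Pi_t\to\mathbb R^d$ whose Jacobian determinant is a nonzero monomial.

**Lemma 6.** *Let $X\subset\mathbb R^N\times[0,1]^d$ be subanalytic, and let $\mathcal G$ be a finite set of subanalytic functions on $X$. There are finitely many charts such that, for every $t$, their images are disjoint subsets of $X_t$ covering it up to a null set, and $G(t,\Phi_t(\cdot))$ is monomial for each chart and each $G\in\mathcal G$.*

*Proof.* We use induction on $d$. For $d=0$, regard $\mathbb R^0$ as a point of mass one. Partition $X$ according to the signs of the functions in $\mathcal G$, and take $\ell=\log|G(t)|$ where $G\ne0$.

For the inductive step, apply the preparation theorem in the last variable $z$, and discard the graphs. After splitting the bases according to whether $\theta\le a$ or $\theta\ge b$, each cylinder has the form
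$$z=\theta\pm\zeta,\qquad\alpha<\zeta<\alpha+\beta,$$
with a fixed sign and subanalytic functions $\alpha\ge0$, $\beta>0$ on the base.

Apply the inductive hypothesis to the base and to the functions $\theta,\alpha,\beta$ and all the $c_i$. Fix one resulting chart $(\Pi',\Phi')$, and regard these functions as monomials on $\Pi'$. On $\Pi'\times(0,\infty)$ define
$$\zeta=\alpha(y')+\beta(y')e^{-y_d},\qquad\Phi(y',y_d)=\big(\Phi'(y'),\theta(y')\pm\zeta\big).$$
This is a $C^1$ bijection onto the part of the cylinder above $\Phi'(\Pi')$. Its Jacobian $\mp\beta e^{-y_d}\det D\Phi'$ is a nonzero monomial.

If $\alpha\equiv0$, then $\zeta$ is monomial. Otherwise $\zeta=e^{\ell_1+b_1}+e^{\ell_2+b_2}$, where $\ell_2-\ell_1$ is nonconstant in $y_d$. In that case cut the domain into two convex sets along the hyperplane $\ell_1=\ell_2$, whose image is null. On the side $\ell_2<\ell_1$,
$$\zeta=\exp\Big(\ell_1+\log\big(e^{b_1}+e^{\ell_2-\ell_1}e^{b_2}\big)\Big).$$
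This is monomial, because $e^{\ell_2-\ell_1}$ is bounded and hence tame. The other side is symmetric.

The functions $c_i\zeta^{e_i}$ with $i\ge1$ in (7) are now bounded monomials, so they are tame. Hence $\log|U|$ composed with them is tame, and $G$ is monomial. ∎

### The Poincaré inequality

Apply Lemma 6 to the family $(S_t)$, taking for $\mathcal G$ the $d$ coordinate functions. Let the $A^i_t$ be the images of the charts. They are open and form definable families.

Fix a nonempty $A=\Phi(\Pi)$. The coordinates of $\Phi$ are bounded monomials, so $|D\Phi(y)v|\lesssim\|v\|_y$. Also $|\det D\Phi|\asymp e^\ell$ for an affine $\ell$. Let $\pi$ be the probability measure on $\Pi$ with density proportional to $e^\ell$. Its image $\nu$ under $\Phi$ has density comparable to $1_A/|A|$.

Take a convex body inside $\Pi$, with cross-ratio distance $\mathsf d$. Integrating along a segment gives
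$$|\Phi(y)-\Phi(y')|\lesssim\log\frac{|a-y'|}{|a-y|}+\log\frac{|y-b|}{|y'-b|}=\log\big(1+\mathsf d(y,y')\big)\le\mathsf d(y,y').$$
Apply cross-ratio isoperimetry to $\pi$ conditioned on this body, and let the body increase to $\Pi$. For every Borel partition $S_1,S_2,S_3$ of $\mathbb R^d$ we obtain
$$\nu(S_3)\gtrsim\operatorname{dist}(S_1,S_2)\,\nu(S_1)\nu(S_2).$$
Thus the Minkowski boundary measure satisfies $\nu^+(S)\gtrsim\min\{\nu(S),1-\nu(S)\}$.

The co-area inequality $\int|\nabla v|\,d\nu\ge\int\nu^+(\{v>t\})\,dt$ (see [BH]) now gives $\int|v|\,d\nu\lesssim\int|\nabla v|\,d\nu$ whenever $v$ has median zero. Subtract a median from $u$ and take $v=\operatorname{sign}(u)|u|^q$. Hölder's inequality yields $\int|u|^qd\nu\lesssim\int|\nabla u|^qd\nu$. Since $\nu$ is comparable to normalized Lebesgue measure on $A$, Theorem 3 follows. ∎

## 5. The upper bound in Theorem 1

Write $\rho=\rho_n$. The class $\mathcal F(s,L)$ is totally bounded in $L^1$, so it contains a finite $n^{-2}$-net $\mathcal F_0$. Replacing $f$ by a nearest net point changes the law of the sample by at most $1/n$ in total variation, and the two densities are within $O(n^{-2})$ in $W_p^p$. It therefore suffices to treat $f\in\mathcal F_0$, with constants independent of $\mathcal F_0$. Fix the polynomials $P^f_Q$ for all $f\in\mathcal F_0$.

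### 5.1 Scales

If $p<2$, put $\tau=p$. If $p\ge2$, choose $\tau\in(1,2)$ so close to $2$ that
$$\frac{p+\tau s}{d+2s}\ge\min\Big\{\frac12,\frac{p+s}{d+s}\Big\}.$$
This is possible because the inequality is strict at $\tau=2$, as one sees by treating $d>p$ and $d\le p$ separately. In both cases,
$$1<\tau<2,\qquad\tau\le p,\qquad n^{-(p+\tau s)/(d+2s)}\le\rho^p.$$
Choose $a$ and $M\ge2$ with $1-1/\tau<a<a+1/M<1/2$.

Let $J$ be the largest integer with $nh_J^{s+d}\ge1$, and put $\lambda_k=h_k^s$. For $0\le k\le J$, let $j_k$ be the largest $j$ with $nh_j^{2s+d}\ge\lambda_k$. Then $k\le j_k\le J$. The side $h_{j_k}$ is the natural bandwidth where the density has size $\lambda_k$ (compare [PR]). For $k\le j\le j_k$ put
$$m_{kj}=\lambda_kh_j^d,\qquad\sigma_{kj}=(nm_{kj})^{-1/2}.$$
Note that $\sigma_{kj}^2\le\lambda_J/\lambda_k\le1$.

**Lemma 7.** *There is $\delta>0$, depending only on $d,s,p$, such that*
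$$h_J^{p+s}\lesssim\rho^p,\qquad h_k^{p-d}m_{kk}\sigma_{kk}\le\rho^p,\qquad h_j^p\lambda_k\sigma_{kj}^\tau\lesssim4^{-\delta(j_k-j)}\rho^p.$$

*Proof.* The first bound is immediate. The second quantity is $n^{-1/2}h_k^{p+(s-d)/2}$. It is monotone in $h_k\in[n^{-1/(s+d)},1]$, with endpoint values $n^{-(p+s)/(d+s)}$ and $n^{-1/2}$.

The third quantity is $n^{-\tau/2}\lambda_k^{1-\tau/2}h_j^{p-\tau d/2}$. If $p\ge\tau d/2$, it is at most $\rho^pn^{-(\tau-1)/2}$. This suffices because $n\ge2^{J(s+d)}$.

If $p<\tau d/2$, it decreases geometrically in $j_k-j$. At $j=j_k$ it is comparable to
$$n^{-\tau/2}\lambda_k^{1-\tau/2}(\lambda_k/n)^{(p-\tau d/2)/(2s+d)}.$$
This expression is monotone in $\lambda_k\in[n^{-s/(s+d)},1]$. Its endpoint values are $n^{-(p+s)/(d+s)}$ and $n^{-(p+\tau s)/(d+2s)}$, and both are at most $\rho^p$. ∎

### 5.2 Layers adapted to a pair of densities

Fix an unordered pair $f,g\in\mathcal F_0$. Put $w=f+g$ and $P_Q=P_Q^f+P_Q^g$. Let $Q_k(x)$ be the cube of $\mathcal D_k$ containing $x$. Define
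$$U_0=\Omega,\qquad\Omega_k=\{x\in U_k:P_{Q_k(x)}(x)>4L\lambda_k\},\qquad U_{k+1}=U_k\setminus\Omega_k.$$
With $C_1=6\cdot2^sL$, we have
$$w\le C_1\lambda_k\ \text{ on }U_k,\qquad w\ge2L\lambda_k\ \text{ on }\Omega_k.\tag{8}$$

The set $U_k$ is defined by the conditions $P_{Q_i(x)}(x)\le4L\lambda_i$ for $i<k$. The last condition gives $w(x)\le6L\lambda_{k-1}$, which implies every condition with $\lambda_i\ge3\lambda_{k-1}$. So only boundedly many conditions are needed.

Consequently, for $Q\in\mathcal D_j$ with $j\ge k$, the sets $Q\cap U_k$ and $Q\cap\Omega_k$, rescaled to the unit cube, belong to one semialgebraic family depending only on $d$ and $s$. By Theorem 3, $Q\cap\Omega_k$ has a partition $\mathcal P_{k,Q}$, up to a null set, into at most $K$ cells $A$ satisfying
$$\int_A|u-u_A|^q\lesssim h_j^q\int_A|\nabla u|^q.\tag{9}$$

**Lemma 8.** *Let $V_k$ be the union of the cubes of $\mathcal D_k$ that meet $\Omega_k$. Then $\sum_k|V_k|\lesssim1$.*

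*Proof.* Let $Q\in\mathcal D_k$ and $x\in Q\cap\Omega_k$. Let $Q'\ni x$ have level $k+i_0$, where $i_0$ is fixed and $2^{-i_0s}\le1/8$. Then $|w-P_{Q'}|\le L\lambda_k/4$ on $Q'$, so $\sup_{Q'}|P_{Q'}|\ge7L\lambda_k/4$.

By equivalence of norms on polynomials of bounded degree, $|P_{Q'}|$ is at least half its supremum on some dyadic subcube of fixed depth. Since $w\ge0$, it follows that $Q$ contains a cube $Q^*\in\mathcal D_{k+i_1}$, with $i_1$ fixed, on which $w\ge L\lambda_k/2$.

Suppose that $R\in\mathcal D_l$ meets $\Omega_l$, that $l\ge k+i_1$, and that $R^*$ meets $Q^*$. Then $R\subset Q^*$, so (8) gives $L\lambda_k/2\le C_1\lambda_l$. Hence $l-k\lesssim1$. The cubes $Q^*$ therefore have bounded overlap, and $|Q|\lesssim|Q^*|$. ∎

### 5.3 The estimator

Let $\mathcal A$ consist of the following sets, for all pairs in $\mathcal F_0$, all $j\ge k$ and all $Q\in\mathcal D_j$:

* the sets $Q\cap U_k$;
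* the cells of the partitions $\mathcal P_{k,Q}$, and all intersections of two cells;
* the sets $\{x\in Q\cap\Omega_k:\pm(P^f_Q-P^g_Q)(x)>t\}$ with $t$ rational.

This class is countable. It is contained in a finite union of definable families depending only on $d$ and $s$. Hence **its VC dimension is bounded in terms of $d$ and $s$ alone**.

Fix a pair $f,g$, a finite signed measure $\eta$, and $Q\in\mathcal D_j$ with $k\le j\le j_k$. Writing $m=m_{kj}$ and $\sigma=\sigma_{kj}$, set
$$Z_{k,Q}(\eta)=\sup_{A\in\mathcal A,\ A\subset Q\cap U_k}\frac{|\eta(A)|}{m\sigma\,(|A|/|Q|+\sigma^2)^a}.$$
Define a seminorm $N_{fg}=N_{gf}$ by
$$N_{fg}(\eta)^M=\sum_{k=0}^J\sum_{j=k}^{j_k}\big(1_{\{j=k\}}+2^{-\delta(j_k-j)}\big)\sum_{Q\in\mathcal D_j}|Q|\,Z_{k,Q}(\eta)^M.$$
Following the minimum-distance principle of Yatracos [Y], let
$$\hat f\in\operatorname*{argmin}_{g\in\mathcal F_0}\ \max_{g'\in\mathcal F_0}N_{gg'}(\mu_n-g).$$

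**Proposition 9.** *For $f\in\mathcal F_0$, we have $\mathbb E_f\max_{g\in\mathcal F_0}N_{fg}(\mu_n-f)^M\lesssim1$.*

**Proposition 10.** *For $f,g\in\mathcal F_0$, we have $W_p^p(f,g)\lesssim\rho^p\big(1+N_{fg}(f-g)^M\big)$.*

These propositions imply the upper bound. Indeed, symmetry and the definition of $\hat f$ give
$$N_{f\hat f}(f-\hat f)\le N_{f\hat f}(\mu_n-f)+N_{\hat ff}(\mu_n-\hat f)\le2\max_gN_{fg}(\mu_n-f).$$

### 5.4 Proof of Proposition 9

We use the following standard bound. Let $\mathcal C$ be a countable class of subsets of a set $B$, of VC dimension at most $V$. Suppose that $f(B)\le b$, and that $f(A)\le v\le b$ for all $A\in\mathcal C$. Then
$$\Big\|\sup_{A\in\mathcal C}|(\mu_n-f)(A)|\Big\|_{L^M}\le C_{V,M}\Big(\sqrt{\frac{v\Lambda}n}+\frac\Lambda n\Big),\qquad\Lambda=\log\frac{eb}v.\tag{10}$$
For the first moment this is the local maximal inequality with envelope $1_B$ ([GK]; [CCK, Corollary 5.1]). Talagrand's inequality [T] gives the higher moments.

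Let $H_k=\{f\le C_1\lambda_k\}$. By (8), $U_k\subset H_k$ for every $g$. Fix $k,j,Q$ and put $B=Q\cap H_k$, so that $f(B)\le C_1m$. The random variable
$$Y=\sup_{A\in\mathcal A,\ A\subset B}\frac{|(\mu_n-f)(A)|}{m\sigma\,(f(A)/m+\sigma^2)^{a+1/M}}$$
does not depend on $g$.

For each $i\ge0$ with $2^{-i}\ge\sigma^2$, apply (10) to the sets $A\subset B$ in $\mathcal A$ with $f(A)\le C_12^{-i}m$. Since $1/n=m\sigma^2$, the resulting bound is $O((i+1)2^{-i/2}m\sigma)$. Each $A$ belongs to a last such class, and for that index $f(A)/m+\sigma^2\gtrsim2^{-i}$. Therefore
$$\|Y\|_{L^M}\lesssim\sum_{i\ge0}(i+1)2^{-i(1/2-a-1/M)}\lesssim1.$$

For $A\subset B$ we have both $f(A)/m\le C_1|A|/|Q|$ and $f(A)\le f(B)$. Thus, for every $g$,
$$Z_{k,Q}(\mu_n-f)^M\lesssim Y^M\big(f(B)/m+\sigma^2\big).$$
Summing over $Q$, $j$ and $k$ gives
$$\mathbb E_f\max_gN_{fg}(\mu_n-f)^M\lesssim\sum_{k=0}^J\Big(\frac{f(H_k)}{\lambda_k}+\frac{\lambda_J}{\lambda_k}\Big)\lesssim1.$$
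The last step uses the pointwise bound $\sum_k\lambda_k^{-1}f\,1_{\{f\le C_1\lambda_k\}}\lesssim1$. ∎

### 5.5 Proof of Proposition 10

Assume $f\ne g$. Let $\xi=f-g$, and take $u,r$ from Lemma 4. Write $Z_{k,Q}=Z_{k,Q}(\xi)$ and $T=\rho^p(1+N_{fg}(\xi)^M)$. By (2), it suffices to show that $\int u\,d\xi\lesssim\Psi(T)$.

For $k<J$ and $k\le j\le j_k$, let $v_{k,j}$ equal $u_A$ on each cell $A\in\mathcal P_{k,Q}$, $Q\in\mathcal D_j$. Put $v_{k,j_k+1}=u$. The sets $\Omega_0,\dots,\Omega_{J-1},U_J$ partition $\Omega$, and $\xi(\Omega)=0$. Telescoping gives $\int u\,d\xi=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
$$\mathrm I=\sum_{j=0}^{J-1}\int_{U_{j+1}}(u_{j+1}-u_j)\,d\xi,\qquad\mathrm{II}=\int_{U_J}(u-u_J)\,d\xi,$$
$$\mathrm{III}=\sum_{k<J}\int_{\Omega_k}(v_{k,k}-u_k)\,d\xi,\qquad\mathrm{IV}=\sum_{k<J}\sum_{j=k}^{j_k}\int_{\Omega_k}(v_{k,j+1}-v_{k,j})\,d\xi.$$

**Term I.** For $Q\in\mathcal D_j$ with $j<J$, put $b_Q=\sum_{Q'}|\xi(Q'\cap U_{j+1})|\le w(Q)$, where the sum is over the children of $Q$. By (3) and Lemma 5, $|\mathrm I|\lesssim\Psi(T_b)$. Lemma 7 gives
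$$h_Q^{p-d}b_Q\lesssim\rho^p\sum_{Q'}Z_{j+1,Q'}\lesssim\rho^p\Big(1+\sum_{Q'}Z_{j+1,Q'}^M\Big).$$
The supremum over $Q\ni x$ is therefore at most $C\rho^p\big(1+\sum_{Q\ni x}\sum_{Q'}Z_{j+1,Q'}^M\big)$. Integrating in $x$ gives $T_b\lesssim T$.

**Term II.** By (3), Hölder's inequality, (8) and Lemma 7,
$$|\mathrm{II}|\lesssim\Psi\big(h_J^pw(U_J)\big)\lesssim\Psi(h_J^{p+s})\lesssim\Psi(T).$$

**Term III.** The cells $A\in\mathcal P_{k,Q}$, with $Q\in\mathcal D_k$ and $k<J$, are pairwise disjoint. By (3), $|u_A-u_Q|\lesssim h_k\inf_Ar^{p-1}+h_k^p$. Also $|\xi(A)|\le w(A)^{1/q}|\xi(A)|^{1/p}$. Hölder's inequality gives $|\mathrm{III}|\lesssim\Psi(T')$, where
$$T'=\sum_{k,Q,A}h_k^p|\xi(A)|\lesssim\rho^p\sum_{k<J}\ \sum_{Q\in\mathcal D_k,\ Q\subset V_k}|Q|\,Z_{k,Q}\lesssim T.$$
Here we used Lemmas 7 and 8 and the inequality $Z\le1+Z^M$.

**Term IV.** Fix $k$, $j$ and a cube $Q\in\mathcal D_j$ meeting $\Omega_k$. Abbreviate
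$$S=Q\cap\Omega_k,\quad h=h_j,\quad\lambda=\lambda_k,\quad z=(1+Z_{k,Q})\sigma,\quad\mathcal E_{k,Q}=\int_Sr^pw.$$
By (8), $w\asymp\lambda$ on $S$. We claim that every $A\in\mathcal A$ with $A\subset S$ satisfies
$$|\xi(A)|\lesssim mz\,\theta^a,\qquad\theta=|A|/|Q|.\tag{11}$$
For $\theta\ge\sigma^2$ this follows from the definition of $Z_{k,Q}$. For $\theta<\sigma^2$, use $|\xi(A)|\lesssim m\theta\le m\sigma^{2(1-a)}\theta^a\le m\sigma\theta^a$.

We next find a function $\chi$ on $S$ such that
$$\int_S(v_{k,j+1}-v_{k,j})\,d\xi=\int_S(v_{k,j+1}-v_{k,j})\chi w,\qquad|\chi|\le1,\qquad\int_S|\chi|^\tau w\lesssim mz^\tau.\tag{12}$$

*Case $j<j_k$.* Intersect the cells of $Q$ with those of its children. This gives at most $2^dK^2$ sets $A$, on each of which $v_{k,j+1}-v_{k,j}$ is constant. Put $\chi=\xi(A)/w(A)$ on each nonempty $A$. By (11),
$$\int_A|\chi|^\tau w\lesssim mz^\tau\theta^{1-(1-a)\tau}\le mz^\tau,$$
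because $(1-a)\tau<1$. This proves (12).

*Case $j=j_k$.* Put $\chi=(f-g)/w$ and $P=P_Q^f-P_Q^g$. Then $|f-g-P|\le2Lh^s$ on $Q$. The maximality of $j_k$ gives $h^s\lesssim\lambda\sigma\le\lambda z$.

For rational $t\ge4Lh^s$, we have $\pm(f-g)>t/2$ on the set $S\cap\{\pm P>t\}$. Applying (11) to these two sets yields
$$|S\cap\{|P|>t\}|\lesssim|Q|\,(\lambda z/t)^{1/(1-a)}.$$
Since $\tau<1/(1-a)$, integration in $t$ gives $\int_S|P|^\tau\lesssim|Q|(\lambda z)^\tau$. The same bound then holds for $f-g$, and (12) follows.

In both cases, (9) and $|\nabla u|^q\le r^p$ give
$$\int_S|v_{k,j+1}-v_{k,j}|^qw\lesssim h^q\mathcal E_{k,Q}.$$
Since $|\chi|^p\le|\chi|^\tau$, the contribution of $(k,j,Q)$ to IV is at most $C\mathcal E_{k,Q}^{1/q}(h^pmz^\tau)^{1/p}$. Write $i=j_k-j$. Hölder's inequality gives
$$|\mathrm{IV}|\lesssim\Big(\sum_{k,j,Q}2^{-\delta iq/p}\mathcal E_{k,Q}\Big)^{1/q}\Big(\sum_{k,j,Q}2^{\delta i}h^pmz^\tau\Big)^{1/p}.$$
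The first sum is $O(\mathcal E)$ because the layers $\Omega_k$ are disjoint. By Lemma 7, the second is at most a constant times
$$\rho^p\sum_{k<J}\sum_{j=k}^{j_k}2^{-\delta(j_k-j)}\sum_{Q\in\mathcal D_j,\ Q\subset V_k}|Q|\big(1+Z_{k,Q}^M\big).$$
This is $O(T)$ by Lemma 8 and the definition of $N_{fg}$. Hence $|\mathrm{IV}|\lesssim\Psi(T)$. ∎

## 6. The lower bound in Theorem 1

The three lower bounds are due to [NWB]. We include short proofs for Hölder balls.

We use Assouad's lemma in the following form. Let $(f_\varepsilon)_{\varepsilon\in\{\pm1\}^N}$ satisfy $W_p(f_\varepsilon,f_{\varepsilon'})\ge\Delta H(\varepsilon,\varepsilon')$, where $H\in[0,1]$ is the normalized Hamming distance. If neighbouring densities have squared Hellinger distance at most a small constant times $1/n$, then the minimax risk is at least $c\Delta$.

**Separated bumps.** Take $j\in\{0,J\}$, $h=h_j/4$ and $t=c(nh_j^{s+d})^{-1/2}$, with $c$ small. Tile $\Omega\cap\{x_1<1/2\}$ by cubes of side $h$, with corners $x_Q$, and group them into $N\asymp h^{-d}$ pairs. Fix a nonzero smooth function $0\le\chi\le1/2$ supported in $(1/3,2/3)^d$.

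On the two cubes of the $i$th pair, let $f_\varepsilon=h^s(1\pm\varepsilon_it)\chi((x-x_Q)/h)$, with opposite signs. Put the remaining mass, which does not depend on $\varepsilon$, on a fixed smooth bump in $\{x_1>2/3\}$.

These densities lie in a fixed Hölder ball. Neighbours have squared Hellinger distance $O(t^2h^{s+d})=O(c^2/n)$. Excess mass in a bump must travel a distance at least of order $h$, so $W_p^p\gtrsim th^{p+s}H$. As $H^{1/p}\ge H$, we may take $\Delta\asymp(th^{p+s})^{1/p}$. The choices $j=0$ and $j=J$ give the first two terms of $\rho_n$.

**Perturbations of the uniform density.** Take a dyadic $h\asymp n^{-1/(d+2s)}$ and a nonzero smooth $\psi$ of mean zero, compactly supported in $(0,1)^d$. Let $\psi_i=\psi((\cdot-x_i)/h)$, where $x_i$ runs over the corners of the dyadic cubes of side $h$. Put $f_\varepsilon=1+ch^s\sum_i\varepsilon_i\psi_i$.

These densities lie in a fixed Hölder ball, and neighbours have squared Hellinger distance $O(c^2/n)$. Testing against the uniformly Lipschitz function $h\sum_i(\varepsilon_i-\varepsilon_i')\psi_i$ gives $W_p\ge W_1\gtrsim h^{s+1}H$. This yields the third term of $\rho_n$ and completes the proof of Theorem 1. ∎
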